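# The generalized upper bound theorem and Björner's monotonicity conjecture for all convex polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kalai's Generalized Upper Bound Conjecture (1991): a convex $d$-polytope with at least as many facets as the cyclic polytope $C(d,n)$ has at least as many faces of every dimension. We also determine the optimal bound on the ratio of any two face numbers of a $d$-polytope. This proves Björner's conjecture that the $f$-vector of every polytope increases on its first quarter and decreases on its last quarter. Finally, we disprove Kalai's conjecture for Eulerian lattices.

## 1. Introduction

Throughout, $d\ge3$, $\delta=\lfloor d/2\rfloor$, and $P$ is an arbitrary convex $d$-polytope. We write $f_i$ for the number of $i$-dimensional faces and $C(d,n)$ for the cyclic $d$-polytope with $n>d$ vertices. Put
$$\rho(j)=\frac12\left[\binom{\lceil d/2\rceil}{j}+\binom{\lfloor d/2\rfloor}{j}\right].$$

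### Previous results

Kalai [15] proved that if $P$ is *simplicial* and $f_{d-1}(P)\ge f_{d-1}(C(d,n))$, then $f_i(P)\ge f_i(C(d,n))$ for all $i$. He conjectured the same for all polytopes, and even for all Eulerian lattices; see [14, Conjectures 4.2 and 4.3]. Björner [7] extended the simplicial theorem to arbitrary pairs of face numbers. The usual reduction of the Upper Bound Theorem to simplicial polytopes does not apply here, because perturbing the vertices increases the numbers that we want to bound from below.

For general polytopes, Hinman [12] answered a question of Bárány by proving $f_j\ge\min(f_0,f_{d-1})$. More precisely, he proved
$$f_j(P)\ge\rho(j)f_0(P),\qquad f_{d-1-j}(P)\ge\rho(j)f_{d-1}(P).\tag{1}$$
He strengthened (1) by a Grassmann angle term in [13], and extended the second inequality to shellable, strongly regular CW spheres and balls in [14]. For an unrestricted number of facets, these are the best previous results we know toward Kalai's conjecture.

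Björner [6] proved partial unimodality for simplicial polytopes. He conjectured that the $f$-vector of every polytope increases on its first quarter and decreases on its last quarter; see [18, Lecture 2]. The inequalities (1) do not address this, since they do not compare two intermediate face numbers.

### New results

**Theorem A (Kalai's conjecture).** *Let $K$ be the boundary complex $\partial P$, or any subcomplex of it. If $f_{d-1}(K)\ge f_{d-1}(C(d,n))$, then*
$$f_i(K)\ge f_i(C(d,n))\qquad(0\le i\le d-1).$$
*If the hypothesis is strict, then so are all the conclusions.*

**Theorem B.** *For every subcomplex $K\subseteq\partial P$ and every $0\le j<\lceil d/2\rceil$,*
$$\frac{f_{d-2-j}(K)}{\rho(j+1)}\ge\frac{f_{d-1-j}(K)}{\rho(j)}.$$
*The inequality is strict if $K=\partial P$ and $j\ge1$. By polarity, every $d$-polytope satisfies*
$$\frac{f_0}{\rho(0)}\le\frac{f_1}{\rho(1)}<\frac{f_2}{\rho(2)}<\dots<\frac{f_{\lceil d/2\rceil}}{\rho(\lceil d/2\rceil)}.\tag{2}$$
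*For $0\le i<j\le d-1$, the infimum of $f_j/f_i$ over all $d$-polytopes is $\rho(j)/\rho(i)$ if $j\le\lceil d/2\rceil$, and is $0$ otherwise.*

Hinman's inequalities say that the first term of (2) is the smallest. Another special case is $f_\delta(K)\le(\delta+2)f_{\delta-1}(K)$ for $d=2\delta+1$. This is the Grünbaum–Kalai–Sarkaria inequality for subcomplexes of polytopes that need not be simplicial. For example, every 5-polytope has $f_2<4f_1$.

**Corollary C (Björner's conjecture).** *Every $d$-polytope satisfies*
$$f_0<f_1<\dots<f_{\lceil(d-1)/4\rceil},\qquad f_{\lfloor3(d-1)/4\rfloor}>\dots>f_{d-2}>f_{d-1}.$$

For a graded lattice, let $f_i$ count the elements of rank $i+1$.

**Theorem D.** *There are Eulerian lattices of rank $6$ with $f_4/f_1$ arbitrarily large, and Kalai's conjecture for Eulerian lattices is false. There are also Eulerian lattices violating Bárány's inequality $f_j\ge\min(f_0,f_{d-1})$.*

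We do not decide Hinman's intermediate conjecture [14, Conjecture 4.4] for shellable spheres that are not polytopal. Our proofs use the linear geometry of the faces.

The proof of Theorem A builds a substitute for the $h$-vector by restricting the Laplace transforms of the cones over the facets to generic subspaces. The proof of Theorem B uses Laplace transforms of the dual cones, together with Karu's hard Lefschetz theorem [16].

## 2. Tools

Let $\widehat P$ be the cone over $P\times\{1\}$ in the Euclidean space $V=\mathbb R^{d+1}$. We identify each face of $P$ with the cone over it, and call the dimension of that cone its *rank*. Thus $f_{k-1}$ counts faces of rank $k$, and the empty face is the cone $0$. "Generic" means lying in a suitable nonempty Zariski open set.

### 2.1. Laplace transforms

For a pointed polyhedral cone $F$ in a Euclidean space, let
$$\psi_F(y)=\int_F\exp(-\langle y,x\rangle)\,dx,$$
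using Lebesgue measure on $\operatorname{span}F$, with $\psi_0=1$. The integral converges when $y$ is positive on $F\setminus0$. For a simplicial cone $\sigma$ with generators $v_1,\dots,v_k$,
$$\psi_\sigma(y)=\frac{\operatorname{vol}(\sigma)}{\prod_i\langle y,v_i\rangle},\tag{3}$$
where $\operatorname{vol}(\sigma)$ is the volume of the parallelepiped on the generators. Triangulating $F$ without new rays expresses $\psi_F$ as a sum of such terms. We regard $\psi_F$ as a nonzero rational function, homogeneous of degree $-\dim F$.

For a facet $R$ of $F$, written $R\lessdot F$, let $\nu_{R,F}\in\operatorname{span}F$ be its inner unit normal. The divergence theorem gives
$$\langle y,u\rangle\,\psi_F(y)=\sum_{R\lessdot F}\langle u,\nu_{R,F}\rangle\,\psi_R(y)\qquad(u\in\operatorname{span}F).\tag{4}$$

Write $Y^\vee$ for the dual of a cone $Y$, taken inside $\operatorname{span}Y$. If a convex polyhedral cone $Y$ is the support of a simplicial fan with maximal cones $\sigma$, then
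$$\sum_\sigma\psi_{\sigma^\vee}=\begin{cases}\psi_{Y^\vee}&\text{if $Y$ is pointed},\\0&\text{otherwise.}\end{cases}\tag{5}$$
This combines two standard facts [4, Chapters 5 and 8]. Duality preserves linear relations among indicator functions of cones. The full-dimensional Laplace transform extends to a valuation that vanishes on lower-dimensional cones and on cones containing a line.

### 2.2. Generic standard monomials

Let $S$ be the ring of polynomial functions on $V$, and let $z_1,\dots,z_{d+1}$ be a basis of the linear forms. Let $M$ be a graded $S$-module with finitely many fixed homogeneous generators $g_\alpha$.

Order the monomials of each total degree by declaring $z^ag_\alpha<z^bg_\beta$ if the first nonzero entry of $a-b$ is positive, or if $a=b$ and $\alpha<\beta$. A monomial is *standard* if its image in $M$ is not a linear combination of smaller monomials. The following facts about generic initial modules are well known.

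**Lemma 1.** *For a generic basis $z$, the following hold in all degrees up to any fixed bound.*

(a) *The standard monomials not involving $z_1,\dots,z_{k-1}$ form a basis of $M/(z_1,\dots,z_{k-1})M$.*

(b) *If $z_iu$ is standard, then so is $u$, and so is $z_lu$ for every $l<i$.*

*Proof.* The monomials involving one of $z_1,\dots,z_{k-1}$ form an initial segment of the order, which gives (a). Multiplication by $z_i$ preserves the order, which gives the first part of (b).

The set of standard monomials is constant on a nonempty Zariski open set of bases. Suppose $z_lu$ is not standard. On that open set we have
$$z_lu=\sum_w c_w(z)\,w,$$
where $w$ runs over the standard monomials smaller than $z_lu$ and the coefficients depend smoothly on the basis. Replace $z_l$ by $z_l+\varepsilon z_i$ and differentiate at $\varepsilon=0$. This expresses a positive multiple of $z_iu$ in terms of the monomials $w$ and, when $z_l$ divides $w$, the monomials $z_iw/z_l$. All of these are smaller than $z_iu$, so $z_iu$ is not standard. ∎

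An *M-sequence* counts, by degree, the members of a nonempty set of monomials closed under division. The next lemma is a form of Green's hyperplane restriction theorem that does not depend on the degree; compare Gao and Ng [10].

**Lemma 2.** *Let $W\ne0$ be a finite-dimensional space of homogeneous rational functions on $V$, all of the same degree. For $0\le t\le d$, let $H(t)$ be the dimension of the restriction of $W$ to a generic $(t+1)$-dimensional linear subspace. Then $H(0)=1$. For integers $r\ge1$ and $2\le t\le d$,*
$$H(t)\ge\binom{r+t}{t}\quad\Longrightarrow\quad H(t-1)\ge\binom{r+t-1}{t-1},$$
*and the same holds with both inequalities strict.*

*Proof.* After multiplying by a common denominator, we may assume that $W$ consists of polynomials of degree $b\ge1$. Apply Lemma 1 to $S/(W)$, and put $x_i=z_{d+1-i}$ for $0\le i\le d$. By (a), $H(t)$ counts the nonstandard monomials of degree $b$ in $x_0,\dots,x_t$.

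Encode the monomial $x_{\lambda_1}\cdots x_{\lambda_b}$, with $\lambda_1\ge\dots\ge\lambda_b\ge0$, by the partition $\lambda$. By (b), the partitions of the nonstandard monomials form a family closed under passing to smaller Young diagrams. With $H(-1)=0$, exactly $H(t)-H(t-1)$ of them have $\lambda_1=t$.

The conjugate $\mu$ of such a partition has $t$ parts. Associate to it the monomial $y_{\mu_1}\cdots y_{\mu_t}$ in new variables. Deleting a part of $\mu$ gives a smaller diagram, so these monomials are closed under division. Hence $(H(t)-H(t-1))_t$ is an M-sequence. Adjoining one more variable shows that $(H(t))_t$ is an M-sequence too.

Macaulay's theorem [17, Chapter 8] now gives $H(t)\le H(t-1)^{\langle t-1\rangle}$. The Macaulay function $a\mapsto a^{\langle t-1\rangle}$ is strictly increasing and sends $\binom{r+t-1}{t-1}$ to $\binom{r+t}{t}$. Both implications follow. ∎

## 3. Proof of Theorem A

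Let $K\subseteq\partial P$ be a subcomplex with $m=f_{d-1}(K)>0$. Define
$$W_k=\operatorname{span}\{\psi_F: F\in K,\ \operatorname{rank}F=k\}.$$
Let $H_k(t)$ be the dimension of the restriction of $W_k$ to a generic $(t+1)$-dimensional subspace of $V$. Put $H_k(-1)=0$ and $H=H_d$.

The numbers $H(t)$ will play the role of the sums $h_0+\dots+h_t$ for a simplicial polytope. Lemma 2 supplies the Macaulay inequalities. We also need substitutes for the formula expressing $f$ in terms of $h$, and for the Dehn–Sommerville equations.

**Lemma 3.** *For $1\le k\le d-1$,*
$$f_{k-1}(K)\ge\sum_{t=0}^{d-1}\binom{d-1-t}{d-1-k}H(t).$$

*Proof.* We first show that
$$H_k(t)\ge H_k(t-1)+H_{k+1}(t)\qquad(0\le t\le k<d).\tag{6}$$
Choose a generic pair of subspaces $L'\subset L$ of dimensions $t$ and $t+1$. Let $\lambda$ be a linear form on $L$ with kernel $L'$.

Let $F\in K$ have rank $k+1$. Since $k+1\ge\dim L$ and $L$ is generic, $L\cap F^\perp=0$. So there is $u\in\operatorname{span}F$ with $\langle y,u\rangle=\lambda(y)$ for all $y\in L$. By (4),
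$$\lambda\cdot W_{k+1}|_L\subseteq W_k|_L.$$
The space on the left has dimension $H_{k+1}(t)$, which proves (6) for $t=0$. For $t\ge1$, no denominator in (3) vanishes identically on $L'$. The space on the left therefore lies in the kernel of the surjection $W_k|_L\to W_k|_{L'}$. This proves (6).

It follows that $H_k(t)\ge\sum_{i\le t}H_{k+1}(i)$ for $t\le k$. Starting from $f_{k-1}(K)\ge H_k(k)$ and applying this $d-k$ times gives the lemma. ∎

The next lemma is a triangularity argument in the spirit of Alon and Kalai [1].

**Lemma 4.** *Let $0\le t\le d$, and let $F_1,\dots,F_s\in K$ have rank $d$. Suppose each $F_l$ has a face of rank at most $t$ that is contained in no $F_i$ with $i<l$. Then $H(t)\ge s$.*

*Proof.* If $t=0$, then $s\le1=H(0)$. Assume $t\ge1$. Enlarge the given face of $F_l$ to a face $G_l\subseteq F_l$ of rank exactly $t$. It is still contained in no earlier $F_i$. Triangulate each $F_i$ without new rays.

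Fix $l$ and write $G=G_l$. Take a generic pair $(y_0,y_1)\in G^\perp\times V$. A ray generator $v$ of $\widehat P$ satisfies $\langle y_0,v\rangle=0$ exactly when $v\in G$. By (3),
$$\lim_{\varepsilon\to0}\varepsilon^t\psi_{F_i}(y_0+\varepsilon y_1)
=\sum_\sigma\frac{\operatorname{vol}(\sigma)}{\prod_{v\in\sigma\cap G}\langle y_1,v\rangle\prod_{v\in\sigma\setminus G}\langle y_0,v\rangle}.\tag{7}$$
Here $\sigma$ runs over the maximal cones of the triangulation of $F_i$ that have $t$ generators in $G$, and the products are over generators.

For $i<l$ the sum is empty, because $F_i\cap G$ has rank less than $t$. For $i=l$ it is nonempty, because the triangulation of $F_l$ restricts to one of $G$. Every summand is positive when $y_0$ is a nonnegative functional on $\widehat P$ exposing $G$ and $y_1$ is positive on $\widehat P\setminus0$. So for $i=l$, the right side of (7) is a nonzero rational function on $G^\perp\times V$.

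A generic $(t+1)$-dimensional subspace $L$ meets $G^\perp$ in a line. Over the set of such $L$, the pairs $(y_0,y_1)\in(L\cap G^\perp)\times L$ form a vector bundle with dense image in $G^\perp\times V$. Hence a generic $L$ contains, for each $l$, a pair at which (7) is valid for all $i\le l$ and nonzero for $i=l$.

Suppose $\sum_{i\le l}c_i\psi_{F_i}$ vanishes on this $L$. Taking the limit (7) gives $c_l=0$. The restrictions $\psi_{F_i}|_L$ are therefore linearly independent. ∎

The following fact is due to Hinman; see [12] and [14, Lemma 3.2]. We include a short proof.

**Lemma 5.** *The facets of $P$ can be ordered so that each facet $F$ has faces $G_F,G'_F$ with the following properties: $F$ is the first facet containing $G_F$, it is the last facet containing $G'_F$, and*
$$\operatorname{rank}G_F+\operatorname{rank}G'_F\le d.$$

*Proof.* Order the vertices of the polar polytope $Q$ by a generic linear function $\eta$. Let $q$ be the vertex corresponding to $F$, and let $u_1,\dots,u_s$ be the edge directions at $q$. Consider the polyhedron
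$$\{a\in(\mathbb R^d)^*: a(u_i)\ge\max(0,\eta(u_i))\text{ for all }i\}.$$
The $u_i$ generate a pointed, full-dimensional cone, so this polyhedron is nonempty and contains no line. Let $a$ be one of its vertices.

Both $a-\eta$ and $a$ attain their minimum over $Q$ at $q$. Let $A$ and $A'$ be the respective minimizing faces. An edge of $A$ at $q$ has $\eta(u_i)=a(u_i)\ge0$, so $q$ is the first vertex of $A$. An edge of $A'$ at $q$ has $\eta(u_i)\le a(u_i)=0$, so $q$ is the last vertex of $A'$.

The $u_i$ whose constraints are tight at $a$ span $\mathbb R^d$, and each is an edge direction of $A$ or of $A'$. Thus $\dim A+\dim A'\ge d$. Let $G_F,G'_F$ be the faces dual to $A,A'$. They have ranks $d-\dim A$ and $d-\dim A'$. ∎

Fix $0\le t\le d-1$. Apply Lemma 4 to the rank $d$ faces of $K$ with $\operatorname{rank}G_F\le t$, in the order of Lemma 5. The remaining ones have $\operatorname{rank}G'_F\le d-1-t$, and we apply Lemma 4 to them in the reverse order. This gives
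$$H(t)+H(d-1-t)\ge m.\tag{8}$$

*Proof of Theorem A.* Let $m_0=f_{d-1}(C(d,n))$ and $r=n-d$. Let $H^\circ(t)=h_0+\dots+h_t$, where $h$ is the $h$-vector of $C(d,n)$. The standard formulas for cyclic polytopes [17, Chapter 8] give
$$H^\circ(t)=\binom{r+t}{t}\quad(t\le\delta),\qquad H^\circ(t)+H^\circ(d-1-t)=m_0.$$
Fix $1\le k\le d-1$ and put $w_t=\binom{d-1-t}{d-1-k}$. Then
$$f_{k-1}(C(d,n))=\sum_i\binom{d-i}{d-k}h_i=\sum_{t=0}^{d-1}w_tH^\circ(t).$$

Write $D=H-H^\circ$ and $t'=d-1-t$. By (8),
$$D(t)+D(t')\ge m-m_0\ge0.\tag{9}$$
If $d$ is odd, this gives $D(\delta)\ge0$. If $d$ is even, it gives $D(\delta)\ge0$ or $D(\delta-1)\ge0$. In either case, Lemma 2 and $D(0)=0$ show that $D(t)\ge0$ whenever $t\le t'$.

The weights $w_t$ are nonnegative and nonincreasing. So for $t\le t'$,
$$w_tD(t)+w_{t'}D(t')=(w_t-w_{t'})D(t)+w_{t'}\bigl(D(t)+D(t')\bigr)\ge0.\tag{10}$$
Summing, with half weight if $t=t'$, and using Lemma 3, we obtain
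$$f_{k-1}(K)-f_{k-1}(C(d,n))\ge\sum_tw_tD(t)\ge0.$$

If $m>m_0$, then $D(t)+D(t')>0$ for all $t$, and the strict form of Lemma 2 gives $D(1)>0$. Since $w_1>0$, inequality (10) is strict for $t=1$. ∎

## 4. Proof of Theorem B and Corollary C

### 4.1. A module that counts faces

The following construction is modeled on Brion's description of equivariant Chow groups by equivariant multiplicities [9]. It does not require $P$ to be rational.

Let $K\subseteq\partial P$ be a nonempty subcomplex. For $G,F\in K$, define a rational function on $\operatorname{span}F$ by
$$\varphi_{G,F}=\begin{cases}\psi_{F^\vee\cap G^\perp}&\text{if }G\subseteq F,\\0&\text{otherwise.}\end{cases}$$
In particular, $\varphi_{F,F}=1$. Put
$$[G]=(\varphi_{G,F})_{F\in K},\qquad N=N(K)=\sum_{G\in K}S\,[G],$$
where $S$ acts on the $F$-component by restriction to $\operatorname{span}F$.

Give a homogeneous function of degree $i$ in the $F$-component the degree $i+\operatorname{rank}F$. Then $N$ is a graded $S$-module and $\deg[G]=\operatorname{rank}G$. Forgetting components gives a surjection $N(\partial P)\to N(K)$.

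The facets of $F^\vee\cap G^\perp$ are the cones $F^\vee\cap G'^\perp$ with $G\lessdot G'\subseteq F$, and their inner unit normals are the vectors $\nu_{G,G'}$. For $\chi\in G^\perp$, apply (4) in each component to the orthogonal projection of $\chi$ onto $\operatorname{span}F$. This gives
$$\langle\chi,\cdot\rangle\,[G]=\sum_{G\lessdot G'\in K}\langle\chi,\nu_{G,G'}\rangle\,[G'].\tag{11}$$

**Lemma 6.** *For a generic basis $z$ and $1\le k\le d$, the degree $k$ part of $N/(z_1,\dots,z_{k-1})N$ has dimension $f_{k-1}(K)$. If this number is positive, then $z_k^k[0]$ is nonzero in the quotient.*

*Proof.* If $\operatorname{rank}G<k$, every linear form is the sum of a form vanishing on $G$ and a combination of $z_1,\dots,z_{k-1}$. Repeated use of (11) shows that the degree $k$ part of the quotient is spanned by the classes $[F]$ with $\operatorname{rank}F=k$.

For each such $F$, choose a nonzero $\xi_F\in\operatorname{span}F$ at which $z_1,\dots,z_{k-1}$ vanish. It spans a generic line in $\operatorname{span}F$. So $z_k$ and all $\varphi_{G,F}$ with $G\subseteq F$ are finite and nonzero at $\xi_F$.

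Evaluating the $F$-component at $\xi_F$ therefore defines a linear functional on the quotient. It takes the value $1$ on $[F]$, vanishes on the classes of the other rank $k$ faces, and is nonzero on $z_k^k[0]$. ∎

### 4.2. A Lefschetz property

**Lemma 7.** *Let $p$ be an interior point of $\widehat P$. Suppose the basis $z$ satisfies $z_1(p)=\dots=z_d(p)=0$ and $z_{d+1}(p)>0$. Put $\ell=z_{d+1}$ and $\overline N=N/(z_1,\dots,z_d)N$. Then $\overline N_i=0$ for $i>d$, and*
$$\ell^{\,d-2t}\,\overline N_t=\overline N_{d-t}\qquad(0\le t\le\delta).$$

*Proof.* The conclusions pass to quotients, so assume $K=\partial P$. We show that $\overline N$ is a quotient of combinatorial intersection cohomology. This is an analogue, for fans, of the lifting of algebraic cycles to intersection homology [2].

**Step 1: the cited facts.** Projection along $p$ identifies $\partial\widehat P$ with a complete fan $\Sigma$ in $V/\mathbb Rp$. The forms $z_1,\dots,z_d$ become a basis of the global linear functions, and $\ell$ becomes a strictly convex conewise linear function.

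Choose a simplicial subdivision $\Delta$ of $\partial\widehat P$. Let $\mathcal A$ be the sheaf on $\Sigma$ of continuous functions that are polynomial on each cone of $\Delta$. Linear functions have degree $1$. For a sheaf $\mathcal F$ on $\Sigma$, write $\mathcal F(G,\partial G)$ for the sections on $G$ that vanish on its boundary. Let $\mathfrak m\subset S$ be the ideal generated by the linear forms.

We use three results. The first two are from [3, 8] and are summarized in [16, Section 1]. The third is [16, Theorem 0.1].

1. *Decomposition theorem.* There is a splitting $\mathcal A=\mathcal L\oplus\mathcal L'$, where $\mathcal L$ is the equivariant intersection cohomology sheaf of $\Sigma$. It is a splitting of sheaves of graded modules over the conewise polynomial functions on $\Sigma$, and hence over $S$.

2. *Poincaré duality.* If $G$ has rank $k$, then $\mathcal A(G,\partial G)/\mathfrak m\mathcal A(G,\partial G)$ and $\mathcal L(G,\partial G)/\mathfrak m\mathcal L(G,\partial G)$ are both one-dimensional in degree $k$. Each of these degree $k$ parts is dual to the constants.

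3. *Hard Lefschetz.* The space $IH=\mathcal L(\Sigma)/(z_1,\dots,z_d)\mathcal L(\Sigma)$ lies in degrees $0,\dots,d$, and $\ell^{d-2t}:IH_t\to IH_{d-t}$ is an isomorphism.

By the third fact, it suffices to construct a graded $S$-linear surjection $\mathcal L(\Sigma)\to N$.

**Step 2: a map from $\mathcal A(\Sigma)$ to $N$.** For $g\in\mathcal A(\Sigma)$, define
$$\pi(g)_F=\sum_{\substack{\sigma\in\Delta,\ \sigma\subseteq F\\ \dim\sigma=\operatorname{rank}F}}g_\sigma\,\psi_{\sigma^\vee},$$
where $g_\sigma$ is the polynomial on $\operatorname{span}F$ that agrees with $g$ on $\sigma$. The map $\pi$ is $S$-linear and preserves degrees. Its $F$-component depends only on $g|_F$.

Fix a generator $v$ of each ray of $\Delta$. Let $x_v$ be the function, linear on each cone of $\Delta$, that equals $1$ at $v$ and $0$ at the other generators. For $\tau\in\Delta$, put $x_\tau=\prod_{v\in\tau}x_v$. The *carrier* of $\tau$ is the smallest face $G$ containing it. We claim that
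$$\pi(x_\tau)=\begin{cases}\operatorname{vol}(\tau)^{-1}[G]&\text{if }\dim\tau=\operatorname{rank}G,\\0&\text{otherwise.}\end{cases}\tag{12}$$

If $G\not\subseteq F$, then $x_\tau$ vanishes on $F$. Suppose $G\subseteq F$. Only cones $\sigma\supseteq\tau$ contribute to the $F$-component. Write $\sigma/\tau$ for the orthogonal projection of $\sigma$ onto $\tau^\perp$. The functions $(x_v)_\sigma$ with $v\in\sigma$ form the basis dual to the generators of $\sigma$, so (3) gives
$$(x_\tau)_\sigma\,\psi_{\sigma^\vee}
=\frac1{\operatorname{vol}(\sigma)\prod_{v\in\sigma\setminus\tau}(x_v)_\sigma}
=\operatorname{vol}(\tau)^{-1}\psi_{(\sigma/\tau)^\vee}.$$
The cones $\sigma/\tau$ are the maximal cones of a simplicial fan with support $F/\tau$. This support is pointed exactly when $\operatorname{span}\tau=\operatorname{span}G$, and in that case its dual is $F^\vee\cap G^\perp$. Thus (12) follows from (5).

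The monomials in the $x_v$ whose supports are cones of $\Delta$ form a basis of $\mathcal A(\Sigma)$, and likewise on subfans [5]. Let $I_G\subseteq\mathcal A(\Sigma)$ consist of the functions that vanish on every face not containing $G$. It is spanned by the monomials whose support has carrier containing $G$.

As an $S$-module, $I_G$ is generated by the squarefree monomials among these. Indeed, suppose $x_v^2$ divides a monomial with support $\tau$. Choose a linear form $\theta$ that agrees with $x_v$ on $\tau$, and replace one factor $x_v$ by $\theta-\sum_{w\notin\tau}\theta(w)x_w$. Then use induction on the degree minus the size of the support. By (12),
$$\pi(I_G)=\sum_{F\supseteq G}S\,[F].\tag{13}$$
Taking $G=0$ shows that $\pi(\mathcal A(\Sigma))=N$.

**Step 3: the summand $\mathcal L(\Sigma)$ maps onto $N$.** Let $G$ have rank $k$. By (13), $\pi$ vanishes on $(I_G)_{k-1}$ and maps $(I_G)_k$ into $\mathbb R[G]$.

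Choose a $k$-dimensional cone $\tau\in\Delta$ contained in $G$. Write $x_\tau=g+g'$ with $g\in\mathcal L(\Sigma)_k$ and $g'\in\mathcal L'(\Sigma)_k$. The splitting commutes with restriction, so $g'\in I_G$.

By the second cited fact, $\mathcal L'(G,\partial G)/\mathfrak m\mathcal L'(G,\partial G)$ is zero in degree $k$. Hence $g'|_G$ is a sum of products of linear forms with elements of $\mathcal A(G,\partial G)_{k-1}$. Each such element is a combination of monomials with carrier $G$, so it extends to an element of $(I_G)_{k-1}$. It follows that $\pi(g')_G=0$.

Now $\pi(g')$ is a multiple of $[G]$, whose $G$-component is $1$. So $\pi(g')=0$, and $\pi(g)=\operatorname{vol}(\tau)^{-1}[G]$. Every generator of $N$ therefore lies in $\pi(\mathcal L(\Sigma))$. ∎

### 4.3. Decomposing the $f$-vector

For $0\le t\le\delta$, let $\Gamma_t$ be the simplicial complex of those subsets of $\{t+1,\dots,d+1\}$ that do not contain $\{2t+1,\dots,d+1\}$. For $t\le k\le d$, the number of its sets of size $k-t$ is
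$$\gamma_{t,k}=\binom{d+1-t}{d+1-k}-\binom{t}{d+1-k}=\sum_{c=t}^{d-t}\binom c{d-k}.\tag{14}$$

**Proposition 8.** *There are finitely many integers $t_\alpha\in[0,\delta]$ and subcomplexes $B_\alpha\subseteq\Gamma_{t_\alpha}$ such that*
$$f_{k-1}(K)=\sum_\alpha b_{\alpha,k}\qquad(1\le k\le d),$$
*where $b_{\alpha,k}$ counts the sets of size $k-t_\alpha$ in $B_\alpha$. Moreover, $t_1=0$, and $b_{1,k}>0$ whenever $f_{k-1}(K)>0$.*

*Proof.* Choose a minimal homogeneous generating set $\{g_\alpha\}$ of $N$ with $g_1=[0]$, and put $t_\alpha=\deg g_\alpha$. The bases $z$ allowed in Lemma 7, for some $p$, form a nonempty Euclidean open set. So we can choose one that is also generic for Lemma 6 and for Lemma 1 in degrees up to $d+1$. Lemma 7 gives $N_i=(\mathfrak mN)_i$ for $i>\delta$, so $t_\alpha\le\delta$.

Fix $\alpha$ and write $t=t_\alpha$. We claim that
$$\ell^{\,d-2t+1}g_\alpha\ \text{ is not standard}.\tag{15}$$
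Every monomial of the same degree involving one of $z_1,\dots,z_d$ is smaller, so we may compute in $\overline N$. If $t=0$, the monomial vanishes there. If $t\ge1$, it lies in
$$\overline N_{d-t+1}=\ell^{\,d-2t+2}\,\overline N_{t-1}.$$
This space is spanned by monomials $\ell^ag_\beta$ with $a\ge d-2t+2$, and these are smaller. This proves (15).

We now use the correspondence between monomials and sets from Kalai's symmetric shifting [15]. Let $t\le k\le d$ and $q=k-t$. The map
$$z_{i_1}\cdots z_{i_q}g_\alpha\longmapsto\{i_1-q+1,\ i_2-q+2,\ \dots,\ i_q\},\qquad k\le i_1\le\dots\le i_q\le d+1,$$
is a bijection onto the $q$-subsets of $\{t+1,\dots,d+1\}$. Let $B_\alpha$ consist of the images of the standard monomials, for all such $k$.

Deleting the $s$-th element of a set corresponds to deleting the factor $z_{i_s}$ and lowering each of $i_1,\dots,i_{s-1}$ by one. By Lemma 1(b), $B_\alpha$ is a simplicial complex.

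A set contains $\{2t+1,\dots,d+1\}$ exactly when its monomial is divisible by $\ell^{d-2t+1}$. So $B_\alpha\subseteq\Gamma_t$ by (15) and Lemma 1(b). The formula for $f_{k-1}(K)$ follows from Lemmas 1(a) and 6.

Finally, $z_k^kg_1$ is the smallest monomial of degree $k$ not involving $z_1,\dots,z_{k-1}$. By Lemma 6, it is standard whenever $f_{k-1}(K)>0$. ∎

### 4.4. The inequalities

A ranked poset has the *normalized matching property* if every subset of a level occupies no larger a fraction of that level than its lower shadow occupies of the level below. By a theorem of Harper and of Hsieh–Kleitman [11], this property passes to the product of two posets that both have it and both have log-concave rank numbers.

The poset $\Gamma_t$ is the product of a Boolean lattice and a Boolean lattice with its top removed, so the theorem applies. Since $B_\alpha$ is a subcomplex,
$$b_{\alpha,k}\ge\frac{\gamma_{t_\alpha,k}}{\gamma_{t_\alpha,k+1}}\,b_{\alpha,k+1}\qquad(\delta\le k<d).\tag{16}$$

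It remains to compare binomial coefficients; see also [7, Lemma 3]. Put $j=d-1-k$, so that $0\le j<\lceil d/2\rceil$. For $\lceil d/2\rceil\le c\le d$, define
$$\beta_c(j)=\binom cj+\binom{d-c}j,\qquad \kappa_c=\binom{d-c}j\Big/\binom cj.$$
From $(j+1)\binom a{j+1}=(a-j)\binom aj$ we obtain
$$(j+1)\frac{\beta_c(j+1)}{\beta_c(j)}=\frac d2-j+\Bigl(c-\frac d2\Bigr)\frac{1-\kappa_c}{1+\kappa_c}.\tag{17}$$
Since $\kappa_c\in[0,1]$ is nonincreasing in $c$, the right side is nondecreasing in $c$. If $j\ge1$, its last term equals $d/2$ at $c=d$ and is at most $1/2$ at $c=\lceil d/2\rceil$.

We have $\beta_{\lceil d/2\rceil}=2\rho$. Pairing $c$ with $d-c$ in (14) therefore gives
$$\frac{\gamma_{t,k}}{\gamma_{t,k+1}}\ge\frac{\rho(j+1)}{\rho(j)},\tag{18}$$
with strict inequality if $t=0$ and $j\ge1$.

*Proof of Theorem B.* Combine (16) and (18), and sum over $\alpha$ using Proposition 8. This gives
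$$f_{d-2-j}(K)\ge\frac{\rho(j+1)}{\rho(j)}f_{d-1-j}(K).$$
If $K=\partial P$, then $b_{1,k+1}>0$, so the term $\alpha=1$ makes the inequality strict for $j\ge1$.

For sharpness, let $n\to\infty$. The polytope $C(d,n)$ has $h_\delta=h_{d-\delta}\sim n^\delta/\delta!$, and its other $h$-numbers are $O(n^{\delta-1})$. Its polar has $f_j=\sum_i\binom{d-i}jh_i$, so $f_j/f_0\to\rho(j)$ for the polar. This gives the stated infimum for $j\le\lceil d/2\rceil$.

For $j>\lceil d/2\rceil$, the polar has $f_j=\binom n{d-j}$. This is of smaller order than $f_i$ for every $i<j$, so the infimum is $0$. ∎

*Proof of Corollary C.* We have $f_1\ge\frac d2f_0>f_0$. If $1\le j<\lceil(d-1)/4\rceil$, then $4j\le d-2$. By (17),
$$\frac{\rho(j+1)}{\rho(j)}\ge\frac{d/2-j}{j+1}\ge1.$$
Hence $f_{j+1}>f_j$ by (2). The decreasing part follows by polarity. ∎

## 5. Proof of Theorem D

Recall that a graded lattice is *Eulerian* if $\sum(-1)^{\operatorname{rank}y}=0$ over every interval with more than one element.

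Fix $q\ge12$. Let $T$ be the simplicial complex on three disjoint copies of $\mathbb Z/q$ whose triangles are the triples $(a,b,c)$, with one entry from each copy, satisfying $a+b+c\in\{0,1\}$. Every vertex link is a $2q$-cycle. So $T$ is a closed surface with $3q$ vertices, $3q^2$ edges and $2q^2$ triangles.

The product $X=T\times T$, with its product cells, is a closed 4-manifold with
$$f(X)=(9q^2,\ 18q^3,\ 9q^4+12q^3,\ 12q^4,\ 4q^4).$$
Its Euler characteristic is $\chi=(q^2-3q)^2<q^4$. Any two of its cells meet in a cell or are disjoint.

Take $s=2\chi+1$ disjoint copies of $X$. There are $s\chi$ unordered pairs of copies. For all but two of these pairs, choose one 4-cell in each of the two copies, never choosing a cell twice. This is possible because $s-1<4q^4$. Replace each chosen pair of cells by its union, regarded as a single element. Adjoin $\hat0$ and $\hat1$, and order by inclusion. The result is a graded poset $\Lambda$ of rank $6$.

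**$\Lambda$ is a lattice.** Two distinct proper elements share at most one copy of $X$. Their intersection is therefore empty or a single cell that belongs to $\Lambda$. So meets exist, and a finite poset with meets and a top element is a lattice.

**$\Lambda$ is Eulerian.** There are three kinds of intervals.

- An interval $[x,y]$ with $x\ne\hat0$ is isomorphic to an interval in the face poset of $X$ with a top adjoined. If $y\ne\hat1$, it is an interval in the face lattice of a polytope. For $y=\hat1$, note that $\sum_{\sigma'\supseteq\sigma}(-1)^{\dim\sigma'}=1$ for every nonempty face $\sigma$ of $T$. The same then holds in $X$, which is the required identity.
- For an interval $[\hat0,y]$ with $\hat0<y<\hat1$, either $y$ is a polytope or its boundary consists of two disjoint 3-spheres. In the second case the boundary has Euler characteristic $0$, as required.
- For $[\hat0,\hat1]$, we have $\sum_{i=0}^4(-1)^if_i(\Lambda)=s\chi-(s\chi-2)=2$, as required.

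**Kalai's conjecture fails.** We have $f_1(\Lambda)=18sq^3$ and $f_4(\Lambda)=4sq^4-s\chi+2>3sq^4$. Thus $f_4/f_1>q/6\ge2$, and this ratio is unbounded as $q\to\infty$. Let $n$ be the least positive integer with $\binom n2>f_1(\Lambda)$. Then
$$f_4(C(5,n))=2\binom{n-3}2\le2f_1(\Lambda)<f_4(\Lambda),\qquad\text{but}\qquad f_1(C(5,n))=\binom n2>f_1(\Lambda).$$

**Bárány's inequality fails.** Let $\Lambda'$ be $(\Lambda\setminus\{\hat1\})^4$ with a top adjoined. This is a graded lattice of rank $21$. Its intervals that avoid the top are products of Eulerian intervals. In an interval ending at the top, the other elements have signed count $(-1)^4=1$, which the top cancels. So $\Lambda'$ is Eulerian.

It has more than $81s^4q^{16}$ coatoms. An element of rank $10$ or $11$ has a coordinate of rank at most $2$, so there are only $O(s^4q^{15})$ such elements.

Glue $\Lambda'$ to its dual by identifying their bottom elements and identifying their top elements. The result is a lattice, and it is Eulerian because the rank is odd. It has $f_0,f_{19}>81s^4q^{16}$ and $f_9=O(s^4q^{15})$. For large $q$, therefore, $f_9<\min(f_0,f_{19})$. ∎
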